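\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{dbp}{$\dbar$-problem for $E$}
\theoremstyle{definition}
\newtheorem*{scp}{Scalar Problem}
\newtheorem{rhp}{Riemann-Hilbert Problem}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\dbar}{{\overline{\partial}}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathbb I}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\OO}{\mathcal O}
\newcommand{\qf}{q_{\mathrm{fg}}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand\mt[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title[Semiclassical NLS after wave breaking]{Semiclassical asymptotics for the defocusing NLS equation after wave breaking via $\bar\partial$ methods}
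\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the solution of the semiclassical defocusing nonlinear Schr\"odinger equation is a modulated finite-gap wave, with explicit phases and error $\OO(\e)$, at every positive time and almost every position. The initial data are smooth WKB data whose Riemann invariants have at most countably many critical points. The proof is a $\dbar$ argument that uses neither analyticity nor an approximation of the scattering data.
\end{abstract}

\maketitle

\section{Introduction}

We study the limit $\e\to0$ of the defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\e q_t+\e^2q_{xx}-2|q|^2q=0,\qquad q(x,0)=A(x)e^{iS(x)/\e}.
\end{equation}
The real functions $A>0$ and $S$ do not depend on $\e$, and we assume that $A-A_\infty$ and $S'$ are Schwartz functions for some constant $A_\infty\ge0$. This covers both decaying and finite density data. For each $\e$ there is a global smooth solution, which approaches its limits at $x=\pm\infty$ rapidly (see \cite{FT,Zh}).

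For a short time $q$ keeps its WKB form \cite{Ge,Gr}. Its amplitude and phase follow the compressible Euler equations, whose Riemann invariants at $t=0$ are
\[
r_\pm=-\tfrac12S'\pm A .
\]
When the Euler solution breaks, oscillations of wavelength $\OO(\e)$ appear. Whitham's theory predicts that from then on
\begin{equation}\label{form}
q(x,t)=\qf\big(a(x,t),b(x,t);\Theta(x,t)/\e\big)+\mathcal E(x,t),
\end{equation}
where $\qf$ is a finite-gap wave with gaps $(a_j,b_j)$ and phases $\Theta_j/\e$, and $\mathcal E$ is small.

Much less than \eqref{form} has been proved; see \cite{Mi} for a survey. Following the work of Lax and Levermore on the KdV equation \cite{LL}, Jin, Levermore and McLaughlin \cite{JLM} found the weak limits of the conserved densities for all times. They treated single-well data, replaced by reflectionless potentials built from WKB eigenvalues. Weak limits do not see the phases. For KdV, the phases were studied by Venakides \cite{Ve} and determined by Deift, Venakides and Zhou \cite{DVZ}, for analytic single-hump data with the reflection coefficient replaced by its WKB approximation. Claeys and Grava \cite{CG} worked with the true KdV solution near the breaking point, again for analytic data with one extremum. For the defocusing NLS equation, Jenkins \cite{Je} obtained \eqref{form} for a single step, whose scattering data are explicit. Strong asymptotics are also known for the Benjamin--Ono equation with rational data \cite{GGM}. We know of no proof of \eqref{form} after breaking for general smooth data.

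The obstacle is that steepest descent deforms contours, while the scattering data of \eqref{nls} oscillate at frequency $1/\e$ and need not be analytic. Dieng and McLaughlin \cite{DM}, building on work of McLaughlin and Miller \cite{MM}, showed in the long-time problem how to do without analytic continuation. One interpolates smoothly between the exact data and what a model problem requires, and estimates the resulting $\dbar$ derivative by double integrals. We apply this idea to exact solutions of the Lax pair instead of the reflection coefficient. The solutions we interpolate are normalized at points of the initial line that move with the spectral parameter.

To state the result, write $\la=u+iv$, and for $v>0$ and $y\in\R$ put
\[
p(y,\la)=\sqrt{(r_+(y)-\la)(\la-r_-(y))},\quad \Re p>0,\qquad
G^y(\la)=-\frac i2S(0)+\int_0^yp(y',\la)\,dy' .
\]
Let $w^y=\Re G^y$ and $\nu^y(u)=\partial_vw^y(u+i0)$.

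\begin{scp}
Given $(x,t)$, find a real, compactly supported $w\in W^{1,3/2}(\R)$ with the following property. Put
\[
G(\la)=-i(\la x+2\la^2t)+\frac1{\pi i}\int_\R\frac{w(u)\,du}{u-\la},
\]
extend $w$ to $\C^+$ as $\Re G$, and let $\nu(u)=\partial_vw(u+i0)$. Then for almost every $u$ there is a $y$ such that $w(u)=w^y(u)$ and $\nu(u)=\nu^y(u)$.
\end{scp}

We will see that this problem has a unique solution, and that for $t>0$ one may take $y=Y(u)$ with $Y$ continuous and nondecreasing. (For $A=0$ one would get the straight line $Y=x+4tu$.) The \emph{gaps} at $(x,t)$ are the components of the set
\[
\{u:\ r_-(Y(u))<u<r_+(Y(u))\}.
\]
On the $j$-th gap the number
\[
\Theta_j=2\Im\big(G(u)-G^{Y(u)}(u)\big)
\]
is independent of $u$. We call $\beta$ an \emph{edge} if $\beta=r(Y(\beta))$ with $r=r_+$ or $r=r_-$. Real points that are neither edges nor in gaps form the \emph{bands}. An edge is \emph{nondegenerate} if $r'(Y(\beta))\ne0$ and $w(u)-w^{\eta(u)}(u)$ is not $\OO((u-\beta)^2)$ as $u\to\beta$, where $\eta$ is the local inverse of $r$. The point $(x,t)$ is \emph{regular} if all its edges are nondegenerate.

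\begin{rhp}\label{model}
Given $a_1<b_1<\dots<a_n<b_n$ and $\phi\in\R^n$, find a $2\times2$ matrix $N$, analytic off $\bigcup[a_j,b_j]$, with at most inverse fourth root singularities at the endpoints, such that $N=\I+\OO(1/\la)$ at infinity and
\[
N_+=N_-\mt0{-e^{i\phi_j}}{e^{-i\phi_j}}0\quad\text{on }(a_j,b_j).
\]
\end{rhp}

This problem is solved by theta functions, and $\qf(a,b;\phi)=2i\lim_{\la\to\infty}\la N_{12}$ is the usual $n$-phase wave. For $n=1$ it equals $\frac12(b_1-a_1)e^{i\phi_1}$. With the same gaps, let $\mathcal P=\la+\OO(1/\la)$ and $\mathcal Q=2\la^2+\OO(1/\la)$ be the normalized Abelian integrals. They are analytic in $\C^+$, continuous up to $\R$, real outside the gaps, and of constant real part on each gap.

\begin{thm}\label{main}
Let $q$ solve \eqref{nls}.
\begin{enumerate}
\item[(i)] The regular points form an open subset $\mathcal R$ of $\{t>0\}$. On $\mathcal R$ the number of gaps is finite and locally constant, and their endpoints are continuous. If $r_+$ and $r_-$ have at most countably many critical points, then for every $t>0$ we have $(x,t)\in\mathcal R$ for almost every $x$.
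\item[(ii)] Uniformly on compact subsets of $\mathcal R$,
\[
q(x,t)=\qf\big(a(x,t),b(x,t);\Theta(x,t)/\e\big)+\OO(\e).
\]
Under the countability assumption in (i), the error also tends to zero in $L^s_{\mathrm{loc}}(dx)$, for every $t>0$ and $1\le s<4$.
\item[(iii)] On $\mathcal R$ we have $\partial_xG=-i\mathcal P$ and $\partial_tG=-i\mathcal Q$. Hence the Whitham equations $\partial_t\mathcal P=\partial_x\mathcal Q$ (in the form of \cite{FFM}) hold in the sense of distributions. Also $\partial_x\Theta_j=-2\Re\mathcal P$ and $\partial_t\Theta_j=-2\Re\mathcal Q$, evaluated on the $j$-th gap.
\end{enumerate}
\end{thm}

Three points deserve comment.
\begin{enumerate}
\item The theorem describes the wave function itself, with its carrier phase, for the unmodified initial value problem.
\item There is no restriction on the time, on the number of phases, or on the number of humps and wells of the data.
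\item The eigenvalues, resonances and reflection coefficient inside the range of $r_\pm$ are never computed.
\end{enumerate}

Several other ideas are borrowed. The Scalar Problem is a version of the variational problem of \cite{LL,JLM}. A finite reference point appears in \cite{EKV}, and solutions of the Lax pair normalized at a finite point are used in \cite{BM}. The Airy parametrix in a non-analytic variable comes from \cite{MM}. Squaring the derivative of $G$ to gain regularity is in the spirit of \cite{DKM}. Obtaining generic regularity from a monotone family follows \cite{KM,FR,CF}.

\section{Proof of the result}

We first solve the Scalar Problem and record two matrix model problems. We then construct the $\dbar$-problem and estimate its solution. Throughout, $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices, $R>\sup|r_\pm|$ is fixed, and
\[
F_y=G-G^y,\qquad \xi=\la+\tfrac12S'(y),\qquad f(u)=x+4tu.
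\]
For real $\la$ we call $y$ \emph{allowed}, \emph{forbidden} or a \emph{turning point} according as $|\xi|>A$, $|\xi|<A$ or $|\xi|=A$.

\subsection{The scalar problem}

In $\C^+$ the function $w$ equals $vf(u)$ plus the Poisson integral of its boundary values. So $\nu=f-|D|w$, where $|D|=(-\partial_u^2)^{1/2}$. The function $w^y$ has the same form with $f\equiv y$. On the real axis,
\[
\partial_yw^y=(A^2-\xi^2)_+^{1/2},\qquad
\partial_y\nu^y=|\xi|(\xi^2-A^2)^{-1/2}\,1_{|\xi|>A}.
\]
By Minkowski's inequality $\nu^y\in L^{3/2}_{\mathrm{loc}}$. For almost every $u$, the curve $\Gamma_u:y\mapsto(w^y(u),\nu^y(u))$ is continuous, both coordinates are nondecreasing, and their sum is a bijection of $\R$.

\begin{prop}\label{exist}
The Scalar Problem has a unique solution, and $\nu$ is bounded in $L^{3/2}_{\mathrm{loc}}$, locally uniformly in $(x,t)$. The solutions belonging to $f_1$ and $f_2$ satisfy
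\begin{equation}\label{comp}
w_1-w_2\le R\sup_{|u|<R}(f_1-f_2)_+\quad\text{on }\R.
\end{equation}
\end{prop}

\begin{proof}
Any solution vanishes outside $(-R,R)$, since every $w^y$ does. Let $c$ be the supremum in \eqref{comp} and put $z=w_1-w_2-c(R^2-u^2)_+^{1/2}$. Recall that $|D|(R^2-u^2)_+^{1/2}=1$ on $(-R,R)$. Where $z>0$, monotonicity of $\Gamma_u$ gives $\nu_1\ge\nu_2$, and so $|D|z\le0$. Therefore
\[
\langle|D|z_+,z_+\rangle\le\langle|D|z,z_+\rangle\le0 ,
\]
and $z\le0$. This proves \eqref{comp} and uniqueness.

For existence fix $k>\sup_{|u|<R}|f|$. Continue the arc $|y|\le k$ of $\Gamma_u$ by two horizontal half-lines. The result is the graph of the subdifferential of a convex function $\Phi_u$ with $\Phi_u(0)=0$. Its Lipschitz constant is at most $\nu^k-\nu^{-k}\in L^{3/2}(-R,R)$. Minimize
\[
\tfrac12\langle|D|w,w\rangle+\int_{-R}^R\big(\Phi_u(w)-fw\big)\,du
\]
over the functions in $H^{1/2}(\R)\subset L^3$ that vanish outside $[-R,R]$. The minimizer satisfies $\nu\in\partial\Phi_u(w)$, and in particular $\nu^{-k}\le\nu\le\nu^k$, almost everywhere in $(-R,R)$.

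The functions $w^{\pm k}$ satisfy the same inclusion with $f\equiv\pm k$. So the argument above gives $w^{-k}\le w\le w^k$. Thus $w$ has compact support in $(-R,R)$, $|D|w\in L^{3/2}(\R)$, and $w\in W^{1,3/2}$. These bounds and the monotonicity of $\partial\Phi_u$ give, for almost every $u$,
\begin{equation}\label{mono}
(w-w^y)(\nu-\nu^y)\ge0\quad\text{for all }y\in\R.
\end{equation}
Choose $y$ with $w^y+\nu^y=w+\nu$. Then \eqref{mono} forces $w=w^y$ and $\nu=\nu^y$.
\end{proof}

It follows that $G$ is continuous up to $\R$. Indicating the dependence on $x$ by a subscript, we also get
\begin{equation}\label{hopf}
w_{x'}-w_x\ge(x'-x)v,\qquad w^{y'}-w^y\ge(y'-y)v\qquad(x'>x,\ y'>y,\ v\geq0).
\end{equation}

\begin{prop}\label{foot}
For $t>0$ there is a function $Y(u)$, nondecreasing in $u$ and jointly continuous in $(u,x,t)$, with the following properties.
\begin{enumerate}
\item[(a)] On $\R$ we have $w=w^{Y}$ everywhere and $\nu=\nu^Y$ almost everywhere.
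\item[(b)] If $y_-<Y(u_0)<y_+$, then $\Re F_{y_-}\ge cv$ and $\Re F_{y_+}\le-cv$ in an upper half-disc centered at $u_0$. The half-disc and $c>0$ can be kept fixed under small changes of $(x,t)$.
\item[(c)] Given $t,u_0,y$, there is at most one $x$ with $Y(u_0)=y$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The nodal line.} Fix $y$ and extend $U=w-w^y$ evenly in $v$. Its Laplacian is the measure $2(\nu-\nu^y)du$ on $\R$. By \eqref{mono}, $U$ is subharmonic where it is positive and superharmonic where it is negative. Hence the sets $\{\pm U>0\}$ have no bounded components. By reflecting paths, the same holds for their intersections with $\C^+$. Near infinity $U/v=x-y+4tu+o(1)$ in $C^1$, so the zero set there is a single curve. Thus each of the sets $\{\pm U>0\}\cap\C^+$ is connected.

Suppose $U$ had a critical point on its zero set in $\C^+$. Joining two positive sectors at that point would give a Jordan curve, on which $U\ge0$, around a negative sector. This contradicts the minimum principle, which also excludes closed nodal curves. So the zero set consists of properly embedded smooth lines, and there is only one because its complement has two components.

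One end of this line goes to $\infty$ and the other approaches $\R$. That end cannot accumulate on an interval. Indeed $U$ would vanish on the interval, so $U/v$ would be real analytic across it and nonzero at some point of it. Hence the line ends at one point $\ell(y)\in\R$, with $U>0$ on its right and $U<0$ on its left.

Call the pair $(y,u_0)$ \emph{matched} if
\[
(u-u_0)(w-w^y)\ge0\quad\text{and}\quad(u-u_0)(\nu-\nu^y)\ge0\quad\text{for almost every }u\in\R.
\]
The pair $(y,\ell(y))$ is matched. The second inequality follows from \eqref{mono} where $U\ne0$, and from the sign of $U$ just above the axis where $U=0$.

\emph{Behavior at a matched pair.} We claim that
\begin{equation}\label{small}
(y,u_0)\text{ matched}\quad\Longrightarrow\quad U(u_0+iv)=o(v)\quad\text{as }v\downarrow0.
\end{equation}
Write $s=u-u_0$ and $m=|D|U=f-y-(\nu-\nu^y)\in L^{3/2}(\R)$. Then
\[
\int\frac{s\,m}{s^2+v^2}\,du=\int\frac{2vs\,U}{(s^2+v^2)^2}\,du\ge0 .
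\]
It follows that
\[
\int_{|s|<1}\frac{|s|\,|\nu-\nu^y|}{s^2+v^2}\,du\le8t+\int_{|s|>1}\frac{|m|}{|s|}\,du ,
\]
so $|\nu-\nu^y|/|s|$ is integrable near $u_0$. Up to $o(1)$, the derivative $\partial_vU(u_0+iv)$ is the Poisson integral of $(\nu-\nu^y)1_{|s|<1}$. Since $v/(s^2+v^2)\le1/|s|$, this tends to zero by dominated convergence. As $U(u_0)=0$, we obtain \eqref{small}.

By \eqref{small} and \eqref{hopf}, each $u_0$ is matched with at most one $y$. For the same reason, a given pair is matched for at most one $x$.

\emph{Definition of $Y$.} The function $\ell$ is nondecreasing by \eqref{hopf}, and injective by what was just shown. For $|u|>R$ we have $\nu^y/y\ge1$, so $\ell(y)\to\pm\infty$ as $y\to\pm\infty$, locally uniformly in $(x,t)$. Put $Y(u)=\inf\{y:\ell(y)>u\}$. Then $\ell(y)<u$ for $y<Y(u)$, and $\ell(y)>u$ for $y>Y(u)$. Letting $y\to Y(u)$ from each side gives (a), and shows that $(Y(u),u)$ is matched. This proves (c).

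By Proposition \ref{exist}, $w$ depends continuously on $(x,t)$ in the uniform norm and $\nu$ does so weakly. So limits of matched pairs are matched, and $Y$ is jointly continuous.

For (b), choose $\delta>0$ with $Y(u_0;x-\delta,t)>y_-+\delta$. In a half-disc at $u_0$ we then have $w_{x-\delta,t}\ge w^{y_-+\delta}\ge w^{y_-}+\delta v$. For $(x',t')$ near $(x,t)$, \eqref{comp} gives $w_{x',t'}\ge w_{x-\delta,t}$ on $\R$, and hence in this half-disc. The other inequality is symmetric.
\end{proof}

If $u_0$ lies in a gap and $y$ is close to $Y(u_0)$, then $\nu=\nu^y$ near $u_0$. So $\Im F_y$ is constant on the axis near $u_0$, and it does not depend on such $y$. This justifies the definition of $\Theta_j$. If $u_0$ lies in a band, then $\Re F_y=0$ on the axis near $u_0$. There is at least one gap, since the equation $2u=(r_++r_-)(Y(u))$ has a solution.

We turn to the edges. Let $\beta$ be an edge with $r'(Y(\beta))\ne0$. Choose $y_-<Y(\beta)<y_+$ close together, and a small disc centered at $\beta$ in which Proposition \ref{foot}(b) holds. We require that for real $u$ in the closed disc, both $Y(u)$ and $\eta(u)$ lie in $(y_-,y_+)$, and that $\eta(u)$ is the only turning point in $[y_-,y_+]$. We treat the case in which $y_+$ is forbidden and $y_-$ is allowed. For the other case, exchange $y_+$ with $y_-$ and change the signs of $F$ and $\Theta$.

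The function $\tau(u)=\int_{\eta(u)}^{y_+}p\,dy$ is smooth. Extend it smoothly to the disc so that $\dbar\tau$ is \emph{flat}, meaning that it vanishes to infinite order on $\R$. In the upper half-disc put
\[
h_0=F_{y_+}+\tau,\qquad H=\partial h_0 .
\]
On the axis $g:=\Re h_0=w-w^{\eta}\ge0$, and $g>0$ exactly on the gaps. Almost everywhere,
\begin{equation}\label{Hbd}
\Re H=g',\qquad \Im H=\nu^{y_+}-\nu=\nu^{\eta}-\nu^Y\in[0,C].
\end{equation}

\begin{prop}\label{edge}
The function $H^2$ extends smoothly across the axis, is real there, and has flat $\dbar$ derivative. It depends continuously on $(x,t)$ in every $C^k$, and it vanishes at each edge in the disc. The edge $\beta$ is nondegenerate if and only if the zero of $H^2$ at $\beta$ is simple.

In that case there is a sign $\kappa=\pm1$ such that, near $\beta$, the set $\kappa(u-\beta)>0$ lies in a gap and the set $\kappa(u-\beta)<0$ lies in a band. If $\Theta$ is the phase of this gap, then
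\begin{equation}\label{zeta}
h:=h_0-i\Theta/2=\tfrac23z^{3/2},
\end{equation}
where $z$ is smooth, real on the axis, $\dbar z$ is flat, $z(\beta)=0$ and $\kappa z'(\beta)>0$. The bounds on $z$ are locally uniform in $(x,t)$.
\end{prop}

\begin{proof}
By \eqref{Hbd} and the M.~Riesz theorem, $F_{y_+}'$ is locally in the Hardy class of exponent $2$, uniformly in $(x,t)$. Where $g>0$ we have $\Im H=0$, and $g'=0$ almost everywhere on $\{g=0\}$. So $H^2$ has real boundary values, attained locally in $L^1$. Extend it by Schwarz reflection. Its distributional $\dbar$ derivative is then $2H\,\partial\dbar\tau$ for $v>0$, the reflection of this for $v<0$, and has no part on the axis. The derivatives of $H$ grow at most like powers of $1/v$, so this function is smooth and flat. Hence $H^2$ is smooth, with locally uniform bounds. Its continuity in $(x,t)$ for $v>0$ then gives continuity in $C^k$.

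In particular $H$ is continuous up to the axis. At an edge, $g$ has a minimum and $\nu^\eta-\nu^Y=\OO(|\eta-Y|^{1/2})\to0$. So $H=0$ there.

If the zero at $\beta$ is multiple, then $g=\OO((u-\beta)^2)$. If it is simple, then $g\sim c|u-\beta|^{3/2}$ with $c>0$ on the side where $H^2>0$. On the other side $g=0$ and there are no edges.

In the simple case $h$ is real on the gap and imaginary on the band. So $\varsigma=h/\sqrt{\kappa(\la-\beta)}$ is real on both sides. After reflection, $\dbar\varsigma$ is smooth and flat, and the singularity at $\beta$ is removable. Thus $\varsigma$ is smooth, with a Taylor series at $\beta$ in powers of $\la-\beta$ alone. The behavior of $g$ shows that $\varsigma=\kappa(\la-\beta)\varsigma_1$ with $\varsigma_1$ smooth and $\varsigma_1(\beta)>0$. Take $z=\kappa(\la-\beta)(\frac32\varsigma_1)^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
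The edges form a compact set. At a regular point they are isolated, so there are finitely many. For nearby $(x,t)$, all edges lie close to the old ones by continuity of $Y$. Near each old edge $H^2$ still has exactly one real zero, which is simple, and a band still lies on one side and a gap on the other. This proves the first two assertions.

Now fix $t$. By Proposition \ref{foot}(c), only countably many $x$ have an edge with $r'(Y(\beta))=0$. For the remaining edges we may take $y_\pm$ rational and use countably many discs, each with a fixed extension of $\tau$. So it suffices to consider one such choice and the pairs $(x,\beta)$ at which $H^2$ has a multiple zero.

Suppose first that the zero is exactly double. Then $H=c(\la-\beta)+\OO(|\la-\beta|^2)$, and $c$ is real because $\Im H\ge0$ on the axis. So for some integer $k$, we have $g>0$ for $0<|u-\beta|<1/k$, and the even extension of $\Re F_{y_+}$ is harmonic in $|\la-\beta|<1/k$. Let $(x,\beta)$ and $(x',\beta')$ be two such pairs with the same $k$, with $x<x'$ and $|\beta-\beta'|<1/k$. Then $0\le g_x(\beta')\le g_{x'}(\beta')=0$, so $\beta=\beta'$. But then $w_{x'}-w_x$ is harmonic and nonnegative near $\beta$ and vanishes at $\beta$, contradicting \eqref{hopf}. Hence double zeros occur for only countably many $x$.

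If the zero has order at least three, then for some $k$ we have $|\Re h_0|\le k|\la-\beta|^{5/2}$ for $|\la-\beta|\le1/k$, $v\geq0$. Take two such pairs with the same $k$ and $|\beta-\beta'|\le\rho\le1/(2k)$. Evaluating \eqref{hopf} at $\beta+i\rho$ gives $|x-x'|\rho\le Ck\rho^{5/2}$. Cover the range of $\beta$ by $\OO(1/\rho)$ intervals of length $\rho$. The corresponding set of $x$ has outer measure $\OO(\rho^{1/2})$ for every small $\rho$, so it is null.
\end{proof}

\subsection{Two model matrix problems}

Write $M^\sharp=\sigma_1\overline M\sigma_1$ and $J=\mt0{-1}10$. Unless otherwise indicated, values on $\R$ are limits from above.

We use the following result from \cite[\S4.2]{DKMVZ}. Consider the jump $J^{-1}$ on finitely many compact intervals and jumps $e^{i\alpha_j\sigma_3}$, with $\alpha_j\in\R$, on the bounded intervals between them. This problem has a solution normalized at infinity, given by theta functions. The solution has determinant one and is $\OO(1+d^{-1/4})$, where $d$ is the distance to the endpoints. The bound is uniform in $\alpha$ and locally uniform in the endpoints.

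Problem \ref{model} reduces to this one. Multiply $N$ on the right by $e^{i\phi_1\sigma_3/2}$ in $\C^+$ and by $Je^{-i\phi_1\sigma_3/2}$ in $\C^-$. The jump becomes $J^{-1}$ outside the gaps and $e^{i(\phi_1-\phi_j)\sigma_3}$ on $(a_j,b_j)$. Now send a point of $(a_1,b_1)$ to infinity by a real M\"obius map. Reversing these steps and renormalizing at $\la=\infty$ gives $N$. By Liouville's theorem it is unique, and therefore
\begin{equation}\label{Nbd}
\det N=1,\qquad N(\bar\la)=N(\la)^\sharp,\qquad |N|\le C(1+d^{-1/4}).
\end{equation}
From now on $N$ is formed with the gaps at $(x,t)$ and with $\phi=\Theta/\e$.

The second model is the Airy problem. For $\kappa\Im\zeta\ge0$ put $\omega=\frac23\zeta^{3/2}$ and
\[
\Psi=\sqrt{\frac\pi2}\mt{\kappa\Bi-i\Ai}{2i\Ai}{\kappa\Bi'-i\Ai'}{2i\Ai'},\qquad
K=\frac{\zeta^{-\sigma_3/4}}{\sqrt2}\mt\kappa i\kappa{-i},\qquad
B=K^{-1}\Psi e^{-\omega\sigma_3}.
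\]
Then $\det B=1$. The asymptotics of the Airy functions give, for $|\zeta|\ge1$,
\begin{equation}\label{Basy}
B=\big(\I+\OO(\zeta^{-3/2})\big)\mt1{-e^{2\omega}1_{|\arg\zeta|>2\pi/3}}01,\qquad
|B'|\le C|\zeta|^{-5/2}+C|\zeta|^{1/2}e^{-c|\Im\zeta||\zeta|^{1/2}} .
\end{equation}
For $|\zeta|\le1$ we have $B=\OO(|\zeta|^{-1/4})$ and $B'=\OO(|\zeta|^{-5/4})$. On the real axis,
\begin{equation}\label{Bjump}
\Psi=\overline\Psi\mt101{-1},\qquad K=\overline K\sigma_3\ \ (\zeta>0),\qquad K=\overline K\sigma_1\ \ (\zeta<0).
\end{equation}

At a nondegenerate edge, let $X=e^{i\Theta\sigma_3/2\e}$ and $\zeta=\e^{-2/3}z(\la)$, so that $\omega=h/\e$. In a small upper half-disc define
\[
P=NXB(\zeta)X^{-1}.
\]

\begin{lem}\label{airy}
We have $\det P=1$ and $|P|\le C(|\la-\beta|+\e^{2/3})^{-1/4}$. Moreover $(\dbar P)P^{-1}=\OO(\e)$, and on the axis $P=P^\sharp V_0$ with
\[
V_0=\mt{e^{-2g/\e}}{-e^{2i\Im F_{y_+}/\e}}{e^{-2i\Im F_{y_+}/\e}}0 .
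\]
\end{lem}

\begin{proof}
We have $NX=(NX)^\sharp J$ on the gap and $NX=(NX)^\sharp$ on the band. Since $\sigma_1J=\sigma_3$, \eqref{Bjump} gives
\[
P=P^\sharp Xe^{-\bar\omega\sigma_3}\mt1{-1}10e^{-\omega\sigma_3}X^{-1}=P^\sharp V_0
\]
on both sides of $\beta$. The same relations show that $NXK(\kappa(\la-\beta))^{-1}$ continues analytically to a punctured disc. By \eqref{Nbd} the singularity is removable, and this function is uniformly bounded. Therefore
\[
P=\OO(1)\,\e^{-\sigma_3/6}\Psi e^{-\omega\sigma_3}X^{-1}=\OO(1)\big(\e^{2/3}(1+|\zeta|)\big)^{-\sigma_3/4}\OO(1),
\]
which is the bound on $P$.

Let $d=|\la-\beta|\ge v$. We have $|\dbar z|\le Cv^3$, $|z|\asymp d$ and $\kappa\Im z\ge cv$. Hence
\[
|(\dbar P)P^{-1}|\le Cd^{-1/2}\e^{-2/3}v^3\,|B'|\,|B^{-1}| .
\]
For $|\zeta|\ge1$ this is at most $C\e v^3d^{-3}+C\e^{-1}v^3e^{-cv^{3/2}/\e}\le C\e$. For $|\zeta|\le1$ it is at most $C\e^{1/3}v^3d^{-2}\le C\e$.
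\end{proof}

\subsection{The $\dbar$-problem for NLS}

Fix a regular point. All estimates below are uniform for $(x,t)$ in a neighborhood of it, by Propositions \ref{foot}(b) and \ref{edge}. Equation \eqref{nls} is the compatibility condition of the Lax pair
\[
\e\psi_x=\mt{-i\la}q{\bar q}{i\la}\psi,\qquad
\e\psi_t=\mt{-2i\la^2-i|q|^2}{2\la q+i\e q_x}{2\la\bar q-i\e\bar q_x}{2i\la^2+i|q|^2}\psi .
\]
Let $T_y(\la)$ be the matrix that carries solutions from $(y,0)$ to $(x,t)$. It is entire, has determinant one, and satisfies $T_y^\sharp=T_y$ for real $\la$. We shall also use the identity
\begin{equation}\label{flux}
\e\,\partial_x\big(|\psi^{(1)}|^2-|\psi^{(2)}|^2\big)=2v|\psi|^2 .
\end{equation}

\subsubsection{Step 1: WKB solutions on the initial line}

Put
\[
\vartheta=\frac14\log\frac{\la-r_-(y)}{\la-r_+(y)},\qquad \Lambda(y)=e^{iS(y)\sigma_3/2\e}e^{\vartheta\sigma_2}.
\]
Then $-\pi/4\le\Im\vartheta\le0$. For real $\la$ we have $\Lambda=\Lambda^\sharp$ at allowed points and $\Lambda=\Lambda^\sharp J$ at forbidden points. Let $\psi_1^y$ and $\psi_2^y$ be the solutions of the Lax pair whose values at $(y,0)$ are the columns of $\Lambda(y)e^{G^y\sigma_3/\e}$. They are analytic for $\la\in\C^+$.

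We say that a solution is of \emph{type 1 at $y$} if its value at $(y,0)$ is $e^{G^y/\e}\Lambda(y)(e_1+\OO(\e))$. It is of \emph{type 2 at $y$} if this value is $e^{-G^y/\e}\Lambda(y)(e_2+\OO(\e))$.

At $t=0$, the substitution $\psi=\Lambda\varphi$ gives $\e\varphi'=(p\sigma_3-\e\vartheta'\sigma_2)\varphi$. The further substitution $\varphi=(\I+\e\vartheta'\sigma_1/(2ip))\tilde\varphi$ removes the term of order $\e$. Since $\Re p\ge0$, Volterra iteration yields the standard estimate:
\begin{equation}\label{wkb}
\psi_1^{y_1}\text{ is of type 1 and }\psi_2^{y_2}\text{ is of type 2 on all of }[y_1,y_2],\text{ with error }\OO(\e\mathcal V).
\end{equation}
Here $\mathcal V=\sup|\vartheta'/p|+\int_{y_1}^{y_2}(|(\vartheta'/p)'|+|\vartheta'^2/p|)\,dy$, and $\e\mathcal V$ is assumed small. The statement includes the limits $y_1=-\infty$ and $y_2=+\infty$.

We also need to pass through one simple turning point, for complex $\la$.

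\begin{lem}\label{turn}
In the setting of Proposition \ref{edge}, let $y\in[y_-,y_+]$. Then $\psi_1^{y_-}$ is of type 1 at $y$, uniformly on compact subsets of the upper half-disc (diameter included) that avoid $r(y)$.
\end{lem}

\begin{proof}
By \eqref{wkb} it suffices to work near a real interval on which $\eta(u)<y$. Write the value of $\psi_1^{y_-}$ at $(y,0)$ as $e^{G^y/\e}\Lambda(y)(e_1+\mathcal F(\la))$.

First let $\la$ be real. If $(\varphi_1,\varphi_2)^T=e^{-iS\sigma_3/2\e}\psi$, then $\varphi_\pm=\varphi_1\mp i\varphi_2$ satisfy $\e\varphi_\pm'=-i(\xi\pm A)\varphi_\mp$. When $r=r_\pm$, use the variable $s$ with $ds=(A\pm\xi)dy$. Then
\[
\e^2\partial_s^2\varphi_\pm=\frac{A\mp\xi}{A\pm\xi}\,\varphi_\pm ,
\]
a real equation with one simple turning point. By \cite[Ch.~11, Theorem 3.1]{Ol}, it has solutions approximated by $\Ai$ and $\Bi$ of the Langer variable, together with their derivatives, with relative error $\OO(\e)$. The combination $\Bi\pm i\Ai$ is asymptotic to a single exponential in the closed half-plane $\mp\Im\zeta\ge0$. This is the side from which the Langer variable is approached as $v\downarrow0$. So a multiple of this solution is of type 1 at both $y_-$ and $y$. At $y_-$ it differs from $\psi_1^{y_-}$ by a relative error $\OO(\e)$. The same approximation shows that no solution grows from $y_-$ to $y$ by more than $Ce^{(w^y-w^{y_-})/\e}$. Hence $\mathcal F=\OO(\e)$ on the real interval.

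For $v\ge\e^{1/3}$, \eqref{wkb} gives $|\mathcal F|\le C\e v^{-5/2}$. Gronwall's inequality gives $|\mathcal F|\le e^{C/\e}$ everywhere. Apply the maximum principle to $\log|\mathcal F|$ in the rectangle of height $\e^{1/3}$ above the interval. Seen from points above a smaller interval $[\alpha_1,\alpha_2]$, the short sides have harmonic measure $\OO(\exp(-c\e^{-1/3}))$. So $|\mathcal F|\le C$ at those points, and therefore $|\mathcal F|\le C\e v^{-3}$ at all heights above $[\alpha_1,\alpha_2]$. Now $(\la-\alpha_1)^3(\la-\alpha_2)^3\mathcal F$ is $\OO(\e)$ on the boundary of a fixed triangle with base $[\alpha_1,\alpha_2]$, and hence inside it.
\end{proof}

\subsubsection{Step 2: local solutions}

Put
\[
Z_y=(\psi_1^y,\psi_2^y)(x,t)\,e^{-G\sigma_3/\e}=T_y\Lambda(y)e^{-F_y\sigma_3/\e}.
\]
Suppose that $\psi_1$ is of type 1 and $\psi_2$ is of type 2 at $y$, and let $\hat Z=(\psi_1,\psi_2)(x,t)e^{-G\sigma_3/\e}$. Then
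\begin{equation}\label{change}
Z_y=\hat Z\,e^{F_y\sigma_3/\e}\big(\I+\OO(\e)\big)e^{-F_y\sigma_3/\e}.
\end{equation}
The first column of the factor multiplying $\hat Z$ is $e_1+\OO(\e)$ when $\Re F_y\ge0$. The second is $e_2+\OO(\e)$ when $\Re F_y\le0$. So if $\Re F_{y_-}\ge0\ge\Re F_{y_+}$, and $\psi_1,\psi_2$ have their types at both points $y_\pm$, then
\begin{equation}\label{principle}
Z[y_-,y_+]:=\big(Z_{y_-}e_1,\;Z_{y_+}e_2\big)=\hat Z\big(\I+\OO(\e)\big).
\end{equation}

We cover $\C$ by finitely many open sets $U_j$, symmetric about $\R$. On the closed upper half of each we define a matrix $E_j$.

\emph{Edge discs.} Around the edges take small disjoint discs, with points $y_\pm$ as before. By Lemma \ref{turn}, $\gamma=\det(\psi_1^{y_-},\psi_2^{y_+})=1+\OO(\e)$. Put
\[
Z=Z[y_-,y_+]\operatorname{diag}(\gamma^{-1},1),\qquad E_j=ZP^{-1}.
\]
Evaluating the two solutions at $(y_+,0)$, we see that for some scalar $\gamma_1$
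\[
Z=T_{y_+}\Lambda(y_+)\mt10{\gamma_1}1e^{-F_{y_+}\sigma_3/\e}.
\]
Let $\la$ be real. Since $\Lambda(y_+)=\Lambda(y_+)^\sharp J$, we get
\[
Z=Z^\sharp e^{-\overline{F_{y_+}}\sigma_3/\e}\mt{-2\Re\gamma_1}{-1}10e^{-F_{y_+}\sigma_3/\e}.
\]
By \eqref{flux}, the quantity $|\psi^{(1)}|^2-|\psi^{(2)}|^2$ for $\psi_1^{y_-}/\gamma$ is the same at $y_+$ and at $y_-$. This says that $-2\Re\gamma_1=|\gamma|^{-2}e^{-2\tau/\e}$. As $g\ge0$, it follows that $Z=Z^\sharp(V_0+\OO(\e))$. Lemma \ref{airy} now gives
\begin{equation}\label{edgeest}
\dbar E_j=E_j\,\OO(\e),\qquad
E_j=E_j^\sharp\Big(\I+\OO\big(\e(|u-\beta|+\e^{2/3})^{-1/2}\big)\Big)\ \text{ on }\R.
\end{equation}
When $y_-$ is the forbidden point, the construction is the same after conjugating the matrices by $J$, which exchanges the columns and changes the signs of $F$ and $\Theta$.

\emph{Gap and band discs.} Remove from $[-R-2,R+2]$ the edge discs shrunk by a factor two. For each remaining point $u_0$ choose $y_-'<Y(u_0)<y_+'$ and a small disc centered at $u_0$, away from the edges. We require that Proposition \ref{foot}(b) holds in it, that $Y(u)\in(y'_-,y'_+)$, and that $[y_-',y_+']$ contains no turning point, for all real $u$ in the closed disc. If the disc meets an edge disc, we also require $[y'_-,y'_+]\subset(y_-,y_+)$. Keep a finite subcover and put
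\[
Z'=Z[y_-',y_+'],\qquad E_j=Z'N^{-1}.
\]
These matrices are analytic for $v>0$.

On a gap, $Z_y=Z_y^\sharp Je^{-i\Theta\sigma_3/\e}$ for $y=y'_\pm$. This relation links each column only to its own conjugate, so it holds for $Z'$ too. It is the jump of $N$, so $E_j=E_j^\sharp$.

On a band, $\Re F_y=0$ and $Z_y=Z_y^\sharp$ for $y=y'_\pm$. By \eqref{wkb} and \eqref{change}, $Z'=Z_{y'_-}(\I+\OO(\e))$ on the axis. So $E_j=E_j^\sharp(\I+\OO(\e))$.

\emph{The outer region.} Let $U_\infty=\{|v|>\delta\}\cup\{|u|>R+1\}$, with $\delta$ so small that the sets now cover $\C$. We have
\[
\vartheta'=\frac{\xi A'-A\xi'}{2(\xi^2-A^2)},
\]
so on $U_\infty$ the estimate \eqref{wkb} holds on the whole line with $\mathcal V=\OO((1+|\la|)^{-2})$. Put
\[
Z_\infty=(\psi_1^{-\infty},\psi_2^{+\infty})(x,t)\,e^{-G\sigma_3/\e},\qquad E_\infty=Z_\infty N^{-1}.
\]
For real $|u|>R+1$ we have $\Re F_y=0$ and $Z_y=Z_y^\sharp$. Hence $E_\infty=E_\infty^\sharp(\I+\OO(\e u^{-2}))$ there.

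The solutions $\psi_1^{-\infty}$ and $\psi_2^{+\infty}$ are scalar multiples of the Jost solutions. Also $G^y=-i\la y-\frac i2S(y)+\OO(1/\la)$ and $G=-i(\la x+2\la^2t)+\OO(1/\la)$. The standard expansion of the Jost solutions \cite[Part I, Ch.~I]{FT} therefore gives, for fixed $\e$ and uniformly in $v\ge0$,
\begin{equation}\label{recon}
Z_\infty=\I+\frac{Z^{(1)}}\la+\OO(\la^{-2}),\qquad q(x,t)=2iZ^{(1)}_{12}.
\end{equation}

\subsubsection{Step 3: interpolation between the local solutions}

\begin{prop}\label{overlap}
On $U_j\cap U_k$ we have $E_j=E_k(\I+\OO(\e))$, unless one set is an edge disc and the other is a band disc. In that case
\[
E_{\mathrm{edge}}=E_{\mathrm{band}}\,N\big(L+\OO(\e)\big)N^{-1},
\]
where $L$ is triangular with unit diagonal, $L-\I=\OO(e^{-cv/\e})$, and $L-\I=\OO(\e)$ on the axis.
\end{prop}

\begin{proof}
The matrices $N^{\pm1}$ are bounded on all overlaps. On an overlap with $U_\infty$, apply \eqref{principle} with $\hat Z=Z_\infty$. If the other set is an edge disc, then $v>\delta$, and $B=\I+\OO(\e)$ by \eqref{Basy}.

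For two gap discs or two band discs, the two intervals $[y'_-,y'_+]$ both contain $Y(u)$, and their union has no turning point. Apply \eqref{wkb} on the union, and \eqref{principle} twice. A gap disc never meets a band disc.

For an edge disc and a gap disc, $\psi_1^{y_-}$ is of type 1 at $y'_\pm$ by Lemma \ref{turn}, and $\psi_2^{y_+}$ is of type 2 there by \eqref{wkb}. So $Z'=Z(\I+\OO(\e))$ by \eqref{principle}. Again $B=\I+\OO(\e)$.

Finally take an edge disc and a band disc. The interval $[y_-,y_+']$ has no turning point. So \eqref{principle} gives $Z'=Z[y_-,y_+'](\I+\OO(\e))$. Write
\[
\psi_2^{y_+}=\gamma_2\,\psi_2^{y_+'}+\varrho\,e^{-2G^{y_+'}/\e}\psi_1^{y_-}.
\]
Taking the determinant with $\psi_1^{y_-}$ gives $\gamma_2=1+\OO(\e)$.

To bound $\varrho$, consider the form $|\psi^{(1)}|^2-|\psi^{(2)}|^2$. On $\Lambda e_1$ and $\Lambda e_2$ it takes the values $\cos(2\Im\vartheta)$ and $-\cos(2\Im\vartheta)$. So it is nonpositive for $\psi_2^{y_+}$ at $y_+$, and by \eqref{flux} also at $y_+'$. At $y_+'$ it is uniformly positive on $\Lambda e_1$, and $\Lambda$ is bounded. Hence $\varrho=\OO(1)$, and
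\[
Z=Z[y_-,y_+']\mt{\gamma^{-1}}{\varrho e^{2F_{y_+'}/\e}}0{\gamma_2}.
\]
The corner entry is $\OO(e^{-cv/\e})$ by Proposition \ref{foot}(b). By \eqref{Basy}, $B^{-1}$ also has the form required of $L$ off the axis, up to $\OO(\e)$. This gives the stated factorization.

On the axis, $N=N^\sharp$, and both $E_{\mathrm{edge}}$ and $E_{\mathrm{band}}$ satisfy $E=E^\sharp(\I+\OO(\e))$. Hence $L=L^\sharp+\OO(\e)$. Since $L$ and $L^\sharp$ are triangular in opposite directions, $L=\I+\OO(\e)$.
\end{proof}

Let $\{\chi_j\}$ be a smooth partition of unity subordinate to $\{U_j\}$ and independent of $\e$. Define
\[
E=\sum_j\chi_jE_j\quad(v\ge0),\qquad E(\bar\la)=E(\la)^\sharp .
\]
A convex combination of $\I$ and $L$ is again triangular with unit diagonal. So Proposition \ref{overlap} shows that $E$ is invertible and that $E^{-1}E_j=\OO(1)$ on $U_j$. On $U_k$ we have
\[
\dbar E=\sum_j(\dbar\chi_j)(E_j-E_k)+\sum_j\chi_j\,\dbar E_j .
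\]
Together with \eqref{edgeest}, this shows that $E$ solves the following problem.

\begin{dbp}
The matrix $E$ is continuous up to $\R$ from each side, and
\begin{itemize}
\item $E=\I+\OO(1/\la)$ at infinity;
\item $\dbar E=EW$ off $\R$, where $W$ is supported in a fixed compact set and
\[
|W|\le C\big(\e+e^{-c|v|/\e}\big);
\]
\item $E_+=E_-(\I+\Delta)$ on $\R$, where
\[
|\Delta|\le C\e(1+|u|)^{-2}\Big(1+\sum_\beta(|u-\beta|+\e^{2/3})^{-1/2}\Big).
\]
\end{itemize}
\end{dbp}

By the Cauchy--Pompeiu formula,
\begin{equation}\label{inteq}
E(\la)=\I+\frac1{2\pi i}\int_\R\frac{E_-\Delta}{u-\la}\,du-\frac1\pi\iint\frac{EW}{s-\la}\,dA(s).
\end{equation}

\subsection{Estimates for the integral equation}

We already have the solution $E$, so only an a priori bound is needed. For a function $M$ on the plane put $\|M\|_*=\sup_{v\ne0}\|M(\cdot+iv)\|_{L^2(\R)}$. For fixed $\e$ we know that $\|E-\I\|_*<\infty$.

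\begin{prop}\label{apriori}
For small $\e$ we have $\|E-\I\|_*\le C\e^{5/6}$.
\end{prop}

\begin{proof}
The bounds on $\Delta$ and $W$ give
\begin{equation}\label{norms}
\|\Delta\|_\infty\le C\e^{2/3},\quad\|\Delta\|_2\le C\e^{5/6},\quad\|\Delta\|_1\le C\e,\quad
\int\|W(\cdot+iv)\|_{s}\,dv\le C\e
\end{equation}
for $s=1,2,\infty$. The Cauchy transform along a horizontal line maps $L^2$ of that line to $L^2$ of any parallel line, with norm at most one. Write the double integral in \eqref{inteq} as an integral of such transforms. Then
\[
\|E-\I\|_*\le\|E_-\Delta\|_2+2\int\|(EW)(\cdot+iv)\|_2\,dv\le C\e^{2/3}\|E-\I\|_*+C\e^{5/6}.
\]
The first term on the right can be absorbed.
\end{proof}

\subsection{Asymptotics for the solution}

Near infinity $Z_\infty=EN$. So \eqref{recon} and \eqref{inteq} give the exact formula
\[
q(x,t)-\qf(a,b;\Theta/\e)=2i\left(-\frac1{2\pi i}\int_\R E_-\Delta\,du+\frac1\pi\iint EW\,dA\right)_{12}.
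\]
Write $E=\I+(E-\I)$ and apply the Cauchy--Schwarz inequality on each horizontal line. By \eqref{norms} and Proposition \ref{apriori}, the right side is $\OO(\e)+\OO(\e^{5/3})$. This proves the first assertion of Theorem \ref{main}(ii).

For the second, note that the energy $\int\big(\e^2|q_x|^2+(|q|^2-A_\infty^2)^2\big)dx$ is conserved and bounded independently of $\e$. So $q(\cdot,t)$ is bounded in $L^4_{\mathrm{loc}}$. Finite-gap waves of the defocusing equation satisfy $|\qf|\le\frac12\sum(b_j-a_j)\le R$ \cite{BT}. The error thus tends to zero almost everywhere and is bounded in $L^4_{\mathrm{loc}}$. Hence it tends to zero in $L^s_{\mathrm{loc}}$ for $s<4$.

It remains to prove (iii). Consider the difference quotients of $w$ in $x$ at a regular point. By \eqref{comp}, they equal $v$ plus the Poisson integral of a uniformly bounded function supported in $[-R,R]$. For small increments they vanish on any compact subset of the bands, and their normal derivatives vanish on any compact subset of the gaps. Every subsequential limit has the same properties. By the maximum principle the only such function is $\Im\mathcal P$. Hence $\partial_xG=-i\mathcal P$, and in the same way $\partial_tG=-i\mathcal Q$. Both are continuous on $\mathcal R$, and equality of mixed distributional derivatives gives the Whitham equations. By reflection the difference quotients of $G$ also converge inside the gaps. Since $\Theta_j=2\Im(G-G^y)(u)$ with $u$ and $y$ locally fixed, the formulas for $\partial_x\Theta_j$ and $\partial_t\Theta_j$ follow. This completes the proof of Theorem \ref{main}.

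\begin{remark}
The theorem says nothing pointwise on the complement of $\mathcal R$. That set contains the points where the number of gaps changes, and there one expects Painlev\'e and soliton asymptotics, as for KdV \cite{CG,Mi}. At a degenerate edge with $r'\ne0$, the function $H^2$ of Proposition \ref{edge} has a multiple zero, and the Airy model would have to be replaced. We have not carried this out. Nor do we treat data that vanish somewhere. If $r_+$ or $r_-$ is constant on an interval, the asymptotic formula still holds on $\mathcal R$, but $\mathcal R$ need not have full measure.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BT} M. Bertola and A. Tovbis, Maximal amplitudes of finite-gap solutions for the focusing nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 354 (2017), 525--547.

\bibitem{BM} D. Bilman and P. D. Miller, A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 72 (2019), 1722--1805.

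\bibitem{CG} T. Claeys and T. Grava, Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann--Hilbert approach, \emph{Comm. Math. Phys.} 286 (2009), 979--1009.

\bibitem{CF} G. Colombo and A. Figalli, Generic regularity of equilibrium measures for the logarithmic potential with external fields, arXiv:2412.15825.

\bibitem{DKM} P. Deift, T. Kriecherbauer and K. T-R McLaughlin, New results on the equilibrium measure for logarithmic potentials in the presence of an external field, \emph{J. Approx. Theory} 95 (1998), 388--475.

\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K. T-R McLaughlin, S. Venakides and X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, \emph{Comm. Pure Appl. Math.} 52 (1999), 1335--1425.

\bibitem{DVZ} P. Deift, S. Venakides and X. Zhou, New results in small dispersion KdV by an extension of the steepest descent method for Riemann--Hilbert problems, \emph{Int. Math. Res. Not.} (1997), no.~6, 285--299.

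\bibitem{DM} M. Dieng and K. D. T-R McLaughlin, Long-time asymptotics for the NLS equation via $\dbar$ methods, arXiv:0805.2807.

\bibitem{EKV} G. A. El, A. L. Krylov and S. Venakides, Unified approach to KdV modulations, \emph{Comm. Pure Appl. Math.} 54 (2001), 1243--1270.

\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.

\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton, Free boundary regularity for almost every solution to the Signorini problem, \emph{Arch. Ration. Mech. Anal.} 240 (2021), 419--466.

\bibitem{FFM} H. Flaschka, M. G. Forest and D. W. McLaughlin, Multiphase averaging and the inverse spectral solution of the Korteweg--de Vries equation, \emph{Comm. Pure Appl. Math.} 33 (1980), 739--784.

\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, An explicit formula for the solution of the Benjamin--Ono equation and its applications, arXiv:2610.00770.

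\bibitem{Ge} P. G\'erard, Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire, \emph{S\'eminaire EDP, \'Ecole Polytechnique}, 1992--1993, Exp. XIII.

\bibitem{Gr} E. Grenier, Semiclassical limit of the nonlinear Schr\"odinger equation in small time, \emph{Proc. Amer. Math. Soc.} 126 (1998), 523--530.

\bibitem{Je} R. Jenkins, Regularization of a sharp shock by the defocusing nonlinear Schr\"odinger equation, \emph{Nonlinearity} 28 (2015), 2131--2180.

\bibitem{JLM} S. Jin, C. D. Levermore and D. W. McLaughlin, The semiclassical limit of the defocusing NLS hierarchy, \emph{Comm. Pure Appl. Math.} 52 (1999), 613--654.

\bibitem{KM} A. B. J. Kuijlaars and K. T-R McLaughlin, Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields, \emph{Comm. Pure Appl. Math.} 53 (2000), 736--785.

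\bibitem{LL} P. D. Lax and C. D. Levermore, The small dispersion limit of the Korteweg--de Vries equation I--III, \emph{Comm. Pure Appl. Math.} 36 (1983), 253--290, 571--593, 809--829.

\bibitem{MM} K. T-R McLaughlin and P. D. Miller, The $\dbar$ steepest descent method for orthogonal polynomials on the real line with varying weights, \emph{Int. Math. Res. Not.} (2008), rnn075.

\bibitem{Mi} P. D. Miller, On the generation of dispersive shock waves, \emph{Physica D} 333 (2016), 66--83.

\bibitem{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{Ve} S. Venakides, The Korteweg--de Vries equation with small dispersion: higher order Lax--Levermore theory, \emph{Comm. Pure Appl. Math.} 43 (1990), 335--361.

\bibitem{Zh} P. E. Zhidkov, \emph{Korteweg--de Vries and Nonlinear Schr\"odinger Equations: Qualitative Theory}, Lecture Notes in Math. 1756, Springer, 2001.

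\end{thebibliography}

\end{document}
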